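\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\supp}{\mathrm{supp}\,}

\begin{document}
\title{\Large\bf Volume entropy along the Ricci flow and Manning's monotonicity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}. In this paper, we prove a sharp monotonicity formula and a rigidity theorem for the volume entropy along the Ricci flow on closed manifolds, with no assumption on the curvature. As applications, we obtain sharp upper bounds for the volume entropy and the bottom of the spectrum of the universal cover, and we extend Manning's monotonicity theorem to all metrics on surfaces of negative Euler characteristic. We also prove that Manning's theorem fails in every dimension $n\geq 3$, even for metrics whose sectional curvature is arbitrarily close to $-1$.

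\section{Introduction}

The volume entropy links the geometry of a closed manifold with its fundamental group and its geodesic flow. For a closed connected Riemannian manifold $(M,g)$ of dimension $n\geq 2$, with universal cover $\widetilde M$, it is defined by
\[
h(g)=\lim_{r\to\infty}\frac1r\log \Vol\, B_{\widetilde M}(o,r)
=\lim_{r\to\infty}\frac1r\log\#\{\gamma\in\pi_1(M):\ d(o,\gamma o)\leq r\}.
\]
It is positive if and only if $\pi_1(M)$ has exponential growth. In negative curvature, it equals the topological entropy of the geodesic flow \cite{M1}.

In \cite{M2}, Manning proved that the volume entropy of a negatively curved surface decreases along the normalized Ricci flow. More precisely, let
\[
\mathcal E(g)=h(g)\,\Vol(M,g)^{1/n}
\]
be the scale invariant entropy. If $n=2$ and $g(0)$ has non-constant negative curvature, then $\mathcal E(g(t))$ is strictly decreasing along the Ricci flow
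\[
\partial_t g=-2\Ric .
\]
Manning raised the problem of extending this theorem to higher dimensions. In \cite{Th}, Thompson discussed the problem and gave a curvature criterion under which the entropy of a negatively curved metric decreases. In \cite{BEH}, Butt, Erchenko and Humbert proved the monotonicity in a sufficiently small neighborhood of a given hyperbolic metric. To our knowledge, the problem has remained open for general metrics of negative curvature, and for surfaces whose curvature changes sign.

Our aim is to settle both cases. We find a quantity which is monotone along every Ricci flow in every dimension. We then show that $\mathcal E$ is always monotone if $n=2$, and need not be monotone if $n\geq 3$.

A smooth family of metrics is called a \emph{super Ricci flow} if
\[
\partial_t g\geq -2\Ric .
\]
Our first result is the following monotonicity and rigidity theorem.

\begin{theorem}\label{T1}
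Let $M$ be a closed connected manifold of dimension $n\geq 2$ whose fundamental group has exponential growth, and let $g(t)$ be a super Ricci flow on $M$. Then
\begin{equation}\label{mono}
t\longmapsto \frac{1}{h(g(t))^2}-\frac{2t}{n-1}
\end{equation}
is non-decreasing. If it takes the same value at two times $t_1<t_2$, then $g(t)$ has constant negative sectional curvature for all $t\in[t_1,t_2]$.
\end{theorem}

The function (\ref{mono}) is constant along the Ricci flow of a hyperbolic metric, so the coefficient $2/(n-1)$ is optimal. Theorem \ref{T1} yields bounds which do not depend on the initial metric. Let $\lambda_0(g)$ be the bottom of the $L^2$-spectrum of $-\Delta$ on $(\widetilde M,g)$.

\begin{theorem}\label{T2}
Let $g(t)$, $t\in(0,T)$, be a super Ricci flow on a closed connected manifold of dimension $n\geq 2$. Then
\[
h(g(t))^2\leq \frac{n-1}{2t},\qquad \lambda_0(g(t))\leq\frac{n-1}{8t},\qquad \forall\, t\in(0,T).
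\]
If one of these is an equality at a time $t_0$, then $g(t)$ has constant sectional curvature $-\frac{1}{2(n-1)t}$ for all $t\in(0,t_0]$.
\end{theorem}

The next result removes the curvature assumption from Manning's theorem, and gives a rate of decay.

\begin{theorem}\label{T3}
Let $M$ be a closed connected surface with $\chi(M)<0$, and let $g(0)$ be any metric of area $-2\pi\chi(M)$. Let $g(t)$ solve the normalized Ricci flow $\partial_tg=-2(K+1)g$, where $K$ is the Gauss curvature. Then, for $0\leq s\leq t$,
\begin{equation}\label{surf}
0\leq 1-h(g(t))^{-2}\leq e^{-2(t-s)}\left(1-h(g(s))^{-2}\right).
\end{equation}
In particular, $h(g(t))$ is strictly decreasing, unless $g(0)$ has constant curvature.
\end{theorem}

In higher dimensions, Manning's problem has a negative answer under any pinching condition.

\begin{theorem}\label{T4}
For every $n\geq 3$ and $\delta\in(0,1)$, there exist a closed $n$-dimensional manifold $M$ and a Ricci flow $g(t)$, $t\in[0,\tau]$, on $M$ such that
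\[
-1-\delta\leq \sec(g(t))\leq -1+\delta,\qquad\forall\, t\in[0,\tau],
\]
and $\mathcal E(g(t))$ is strictly increasing on $[0,\tau]$. Equivalently, the topological entropy of the geodesic flow strictly increases along the corresponding normalized Ricci flow.
\end{theorem}

\begin{remark}{\rm
For negatively curved metrics, the method of \cite{M2,Th} is to combine the Riccati equation with the Katok--Knieper--Weiss formula \cite{KKW} for the derivative of the entropy. We follow the same scheme in the proof of Theorem \ref{T1}. For a general metric, the geodesic flow need not be Anosov and $h$ need not be the topological entropy. We therefore work with invariant measures carried by globally minimizing geodesics, for which the derivative formula is replaced by an inequality of the type introduced by Katok \cite{Ka}.}
\end{remark}

\begin{remark}{\rm
If $\Ric_g\geq-(n-1)g$, then $g(t)=2(n-1)t\,g$ is a super Ricci flow. Thus Theorem \ref{T2} contains the classical bound $h(g)\leq n-1$ and the theorem of Ledrappier and Wang \cite{LW}, which says that equality holds only for hyperbolic metrics.}
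\end{remark}

\begin{remark}{\rm
Let $\overline{\Scal}$ be the mean scalar curvature. Along a Ricci flow, Theorem \ref{T1} gives
\[
\frac{d}{dt}\log\mathcal E\leq-\frac{h^2}{n-1}-\frac{\overline{\Scal}}{n}
\]
for almost every $t$. Hence $\mathcal E$ is non-increasing as long as $\overline{\Scal}\geq-\frac{n}{n-1}h^2$. For $n=2$ this condition is Katok's inequality \cite{Ka}, and it always holds. For $n\geq3$ it can be violated by a small, rapidly oscillating deformation of a hyperbolic metric. The manifolds in Theorem \ref{T4} are cyclic covers of large degree of a fixed hyperbolic manifold. There is no conflict with \cite{BEH}, where the manifold is fixed before the neighborhood is chosen.}
\end{remark}

The plan of the paper is the following. Section 2 is devoted to invariant measures on minimizing geodesics, and Section 3 to the case of equality. In Section 4, we prove Theorems \ref{T1}, \ref{T2} and \ref{T3}. In Section 5, we construct a local deformation of the hyperbolic metric, which is used in Section 6 to prove Theorem \ref{T4}.

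\section{Invariant measures on minimizing geodesics}

In this section and the next one, $(M,g)$ is a fixed closed connected Riemannian manifold. Let $\pi:T^1M\to M$ be the unit tangent bundle and $\varphi_s$ the geodesic flow. For a $\varphi_1$-invariant probability measure $\mu$, let $h_\mu$ be the entropy of $\varphi_1$ with respect to $\mu$. Let $\mathcal L\subset T^1M$ be the set of vectors whose geodesic lifts to a globally minimizing geodesic of $\widetilde M$. This set is compact and flow invariant.

The construction in the following proposition goes back to Manning \cite{M1}; see also \cite[Theorem 9.6.7]{KH}.

\begin{proposition}\label{P1}
Suppose that $h(g)>0$. Then there is a flow invariant probability measure $\mu$ on $\mathcal L$ such that $h_\mu\geq h(g)$ and, for every Riemannian metric $g'$ on $M$,
\begin{equation}\label{katok}
h(g')\int |\xi|_{g'}\,d\mu(\xi)\geq h(g).
\end{equation}
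\end{proposition}

\noindent{\it Proof}. Since $h(g)>0$, there are integers $T_j\to\infty$ such that the shell $\{T_j\leq d(o,\cdot)<T_j+1\}$ contains $e^{(h(g)+o(1))T_j}$ points of the orbit of $o$. We may keep a fixed positive proportion of these points so that their mutual distances are at least $4$. Join $o$ to each of them by a minimizing unit speed geodesic, and let $E_j\subset T^1M$ be the set of initial vectors. Then
\begin{equation}\label{card}
\lim_{j\to\infty}T_j^{-1}\log\#E_j=h(g).
\end{equation}

Two of these geodesics start at the same point of $\widetilde M$, and are at distance at least $2$ at time $T_j$. So at some time in $[0,T_j]$ their distance equals $r_0=\min\{1,\mathrm{inj}(M)\}$, both in $\widetilde M$ and in $M$. The maps $\varphi_s$, $0\leq s\leq1$, are uniformly equicontinuous. Hence there is $r_1>0$, independent of $j$, such that $E_j$ is $(T_j,r_1)$-separated for $\varphi_1$. Set
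\[
\nu_j=\frac{1}{T_j\,\#E_j}\sum_{\xi\in E_j}\sum_{i=0}^{T_j-1}\delta_{\varphi_i\xi},
\qquad
\mu_j=\int_0^1(\varphi_s)_*\nu_j\,ds .
\]
After passing to a subsequence, $\nu_j$ converges weakly to a $\varphi_1$-invariant measure $\nu$. Misiurewicz's lemma \cite[Lemma 4.5.2]{KH} states that such a limit satisfies $h_\nu\geq\limsup_j T_j^{-1}\log\#E_j$. The measures $\mu_j$ converge to the flow invariant measure $\mu=\int_0^1(\varphi_s)_*\nu\,ds$. Each $(\varphi_s)_*\nu$ has entropy $h_\nu$, so the concavity of the entropy and (\ref{card}) give $h_\mu\geq h_\nu\geq h(g)$.

For $a>0$, the set of vectors whose lifted geodesic minimizes on $[-a,a]$ is closed, and its $\mu_j$-measure is at least $1-2a/T_j$. It therefore has full $\mu$-measure. Letting $a\to\infty$, we get $\mu(\mathcal L)=1$.

It remains to prove (\ref{katok}). Put $\ell=\int|\xi|_{g'}d\mu$ and fix $\eta>0$. The mean $g'$-length of our geodesics, restricted to $[0,T_j]$, is $(\ell+o(1))T_j$. By Markov's inequality, a proportion of them bounded away from zero have $g'$-length at most $(\ell+\eta)T_j$. The corresponding orbit points lie in the $g'$-ball of center $o$ and radius $(\ell+\eta)T_j+C$, with $C$ independent of $j$. By (\ref{card}), we obtain $h(g')(\ell+\eta)\geq h(g)$. Let $\eta\to0$. \hfill$\square$

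\medskip

We now recall Green's solution of the Riccati equation \cite{Gr,Es}. Its construction involves only one geodesic without conjugate points, and a bound on the curvature. For $\xi\in T^1M$, let $\mathcal R(\xi)=R(\cdot,\xi)\xi$ be the Jacobi operator on $\xi^\perp$. We identify the normal spaces along a geodesic by parallel transport, and write $'$ for $d/ds$.

Let $\xi\in\mathcal L$ and $T>0$. There is a unique matrix solution of
\[
A_T''+\mathcal RA_T=0,\qquad A_T(-T)=0,\quad A_T(0)=I.
\]
As $T\to\infty$, the symmetric operators $A_T'(0)$ decrease to a limit $U(\xi)$. The map $U$ is Borel and bounded on $\mathcal L$. Along each orbit it is smooth and satisfies
\begin{equation}\label{ricc}
U'+U^2+\mathcal R=0.
\end{equation}

The next proposition is essentially due to Freire and Ma\~n\'e \cite{FM}, who treated manifolds without conjugate points. We include a proof, since our metric may have conjugate points outside $\mathcal L$.

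\begin{proposition}\label{P2}
Let $\mu$ be a flow invariant probability measure on $\mathcal L$. Then
\begin{equation}\label{two}
h_\mu\leq\int \tr U\,d\mu,\qquad \int \Ric(\xi,\xi)\,d\mu=-\int \tr (U^2)\,d\mu .
\end{equation}
Consequently,
\begin{equation}\label{key}
\int \Ric(\xi,\xi)\,d\mu\leq-\frac{h_\mu^2}{n-1}.
\end{equation}
\end{proposition}

\noindent{\it Proof}. Take the trace of (\ref{ricc}) and integrate it over $s\in[0,1]$ and over $\mu$. The term containing $U'$ vanishes by invariance. This proves the identity in (\ref{two}).

The flow direction has Lyapunov exponent zero. On the complementary subbundle, $d\varphi_s$ acts on the pairs $(Y,Y')$, where $Y$ is a normal Jacobi field. Put $Z=Y'-UY$. This change of variables is bounded and has a bounded inverse. By (\ref{ricc}), it turns the Jacobi equation into
\begin{equation}\label{tri}
Y'=UY+Z,\qquad Z'=-UZ.
\end{equation}

We claim that a solution of $Z'=-UZ$ which is square integrable on $(-\infty,0]$ is zero. Let $W(s)=A_T(s)Z(0)$. This is a Jacobi field with $W(-T)=0$ and $W(0)=Z(0)$. By (\ref{tri}), applied to $W$, and the symmetry of $U$,
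\[
\langle W'-UW,W\rangle'=|W'-UW|^2,\qquad \langle W,Z\rangle'=\langle W'-UW,Z\rangle .
\]
Integrating over $[-T,0]$, and using the Cauchy--Schwarz inequality, we get
\begin{align*}
|Z(0)|^4&\leq\int_{-T}^0|W'-UW|^2ds\int_{-\infty}^0|Z|^2ds\\
&=\big\langle (A_T'(0)-U(\xi))Z(0),Z(0)\big\rangle\int_{-\infty}^0|Z|^2ds .
\end{align*}
The right hand side tends to $0$ as $T\to\infty$, and the claim follows.

By Oseledets' theorem, a positive exponent of the cocycle $Z'=-UZ$ would give a non-zero solution which decays exponentially as $s\to-\infty$. So this cocycle has no positive exponent, $\mu$-almost everywhere. The cocycle $Y'=UY$ is its inverse transpose, and thus has no negative exponent. The exponents of the triangular system (\ref{tri}) are those of its two diagonal blocks. Hence the sum $\chi^+$ of the positive exponents of $\varphi_1$ equals the sum of all the exponents of $Y'=UY$. By Liouville's formula for the determinant,
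\[
\chi^+(\xi)=\lim_{T\to\infty}\frac1T\int_0^T\tr U(\varphi_s\xi)\,ds .
\]
Ruelle's inequality $h_\mu\leq\int\chi^+d\mu$ (see \cite{Ru}) now gives the inequality in (\ref{two}). Finally,
\begin{equation}\label{cs}
h_\mu^2\leq\Big(\int\tr U\,d\mu\Big)^2\leq(n-1)\int\tr(U^2)\,d\mu,
\end{equation}
which proves (\ref{key}). \hfill$\square$

\section{The case of equality}

We need the following theorem of Ledrappier and Young \cite[Theorem A and Corollary 6.1.4]{LY}. Let $f$ be a $C^2$ diffeomorphism of a closed manifold. Let $\nu$ be an ergodic invariant measure whose entropy is positive and equals the sum of its positive Lyapunov exponents. Then there is a measurable partition such that almost every atom lies in an unstable manifold and contains an open subset of it. On almost every atom, the conditional measure of $\nu$ has a strictly positive density with respect to the Riemannian measure of the unstable manifold.

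\begin{proposition}\label{P3}
Let $\mu$ be a flow invariant probability measure on $\mathcal L$ with $h_\mu>0$. If equality holds in (\ref{key}), then $g$ has constant sectional curvature $-c^2$, where $c=h_\mu/(n-1)$.
\end{proposition}

\noindent{\it Proof}. Both inequalities in (\ref{cs}) are equalities, so $U=cI$ almost everywhere. Hence $U\equiv cI$ along almost every orbit, and (\ref{ricc}) gives $\mathcal R=-c^2I$ almost everywhere. By continuity,
\begin{equation}\label{jac}
\mathcal R(\xi)=-c^2I,\qquad\forall\,\xi\in\supp\mu .
\end{equation}
The set $\supp\mu$ is flow invariant. On it, the only positive exponent is $c$, with multiplicity $n-1$, and the unstable space is
\[
E(\xi)=\{(Y,Y')=(w,cw):\ w\in\xi^\perp\}.
\]
This formula defines a smooth distribution $E$ on the whole of $T^1M$.

By Ruelle's inequality, almost every ergodic component of $\mu$ for $\varphi_1$ has entropy at most $(n-1)c$. The mean of these entropies is $h_\mu=(n-1)c$. So there is a component $\nu$ which is carried by $\supp\mu$ and has entropy $(n-1)c$.

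Apply the Ledrappier--Young theorem to $\nu$. We obtain an open $(n-1)$-disc $N$ in an unstable manifold such that Lebesgue almost every $\xi\in N$ satisfies
\[
\xi\in\supp\mu,\qquad T_\xi N=E(\xi).
\]
As $N$ is of class $C^1$, both properties hold at every point of $N$. Since $N$ is tangent to a smooth distribution of the same dimension, it is smooth.

Define $\Phi:\mathbb R\times N\to M$ by $\Phi(s,\xi)=\pi(\varphi_s\xi)$. By (\ref{jac}), the Jacobi field with initial data $(w,cw)$ is $e^{cs}$ times the parallel transport of $w$. Therefore $\Phi$ is a local diffeomorphism and
\[
\Phi^*g=ds^2+e^{2cs}g_N,\qquad g_N=(\pi|_N)^*g .
\]
If $n\geq3$, a plane tangent to $\{s\}\times N$ has sectional curvature $e^{-2cs}\sec(g_N)-c^2$. This stays bounded as $s\to-\infty$, because $M$ is compact. Hence $g_N$ is flat. For $n=2$ it is flat trivially. It follows that $\Phi^*g$ has constant curvature $-c^2$.

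It remains to see that $\Phi$ is onto. Let $D$ be the diameter of $M$. Choose $\xi_0\in N$ and $r>0$ such that the closed $g_N$-ball $\overline B(\xi_0,r)$ is compact. Choose $s$ with $e^{c(s-D)}r>D$. Every curve of length at most $D$ starting from $(s,\xi_0)$ stays in the compact set $[s-D,s+D]\times\overline B(\xi_0,r)$. So every curve of $M$ of length at most $D$ starting from $\Phi(s,\xi_0)$ lifts through $\Phi$. Such curves reach every point of $M$. \hfill$\square$

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

\noindent{\bf Proof of Theorem \ref{T1}}. Write $h(t)=h(g(t))$ and $S_t=\frac12\partial_tg$. If $g'\leq a^2g$, then $h(g')\geq h(g)/a$. Hence $h(t)$ is locally Lipschitz.

Let $t$ be an interior time at which $h$ is differentiable, and let $\mu$ be the measure given by Proposition \ref{P1} for $g(t)$. Uniformly over the $g(t)$-unit vectors $\xi$, we have
\[
|\xi|_{g(t+\varepsilon)}=1+\varepsilon S_t(\xi,\xi)+O(\varepsilon^2).
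\]
By (\ref{katok}), for small $\varepsilon$ of either sign,
\[
h(t+\varepsilon)\geq h(t)\Big(1-\varepsilon\int S_t(\xi,\xi)\,d\mu\Big)-O(\varepsilon^2).
\]
Therefore $h'(t)=-h(t)\int S_t(\xi,\xi)\,d\mu$. Using $S_t\geq-\Ric$, the inequality (\ref{key}) and $h_\mu\geq h(t)$, we obtain
\begin{equation}\label{ode}
h'(t)\leq h(t)\int\Ric(\xi,\xi)\,d\mu\leq-\frac{h(t)\,h_\mu^2}{n-1}\leq-\frac{h(t)^3}{n-1}.
\end{equation}
Thus $(h^{-2})'\geq 2/(n-1)$ almost everywhere, and (\ref{mono}) is non-decreasing.

Suppose that (\ref{mono}) takes the same value at $t_1<t_2$. It is then constant on $[t_1,t_2]$. So, at every $t\in(t_1,t_2)$, the function $h$ is differentiable and all the inequalities in (\ref{ode}) are equalities. By Proposition \ref{P3}, $g(t)$ has constant curvature $-h(t)^2/(n-1)^2$. This extends to $t_1$ and $t_2$ by continuity. \hfill$\square$

\medskip

\noindent{\bf Proof of Theorem \ref{T2}}. By \cite{Br}, we have $\lambda_0\leq h^2/4$ when $\widetilde M$ is non-compact. If $\widetilde M$ is compact, then $\lambda_0=h=0$. So it suffices to treat $h$, and we may assume that $h>0$.

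The function (\ref{mono}) is non-decreasing and larger than $-2t/(n-1)$. Its limit as $t\to0$ is therefore non-negative, and so it is non-negative on $(0,T)$. This is the bound $h(t)^2\leq(n-1)/(2t)$. If equality holds at $t_0$, then (\ref{mono}) vanishes on $(0,t_0]$. By Theorem \ref{T1}, for $t\leq t_0$ the metric $g(t)$ has constant curvature, equal to $-h(t)^2/(n-1)^2=-\frac1{2(n-1)t}$. \hfill$\square$

\medskip

\noindent{\bf Proof of Theorem \ref{T3}}. The normalized flow preserves the area. Katok \cite{Ka} proved that $h(g)^2\,\mathrm{Area}(g)\geq-2\pi\chi(M)$ for every metric $g$ on $M$. This gives $h(t)\geq1$, which is the first inequality in (\ref{surf}).

Put $1+2\sigma=e^{2t}$ and $\hat g(\sigma)=e^{2t}g(t)$. Then $\hat g$ solves the Ricci flow in the variable $\sigma$, and
\[
h(\hat g(\sigma))^{-2}-2\sigma=1-e^{2t}\left(1-h(t)^{-2}\right).
\]
By Theorem \ref{T1}, the left hand side is non-decreasing. This proves (\ref{surf}), and shows that $h(t)$ is non-increasing.

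Suppose that $h(s)=h(t)$ for some $s<t$. Then (\ref{surf}) forces $h(s)=h(t)=1$. By the rigidity part of Theorem \ref{T1}, $g(t)$ has constant curvature, and so it is a fixed point of the normalized flow. Two Ricci flows on a closed manifold which agree at one time agree at all earlier times \cite{Ko}. Hence $g(0)=g(t)$. \hfill$\square$

\section{A local deformation of the hyperbolic metric}

It is classical that a rapidly oscillating trace-free deformation lowers the total scalar curvature. We show that this can be done without shortening any geodesic which crosses the deformed region, and with an arbitrarily small change of the sectional curvature.

Let $g_0$ be the metric of curvature $-1$ on $\mathbb H^n$. Let $B_1\subset B_2\subset B_3$ be concentric open balls of radii $r$, $2r$ and $3r$.

\begin{proposition}\label{P4}
Let $n\geq3$, $r>0$ and $\delta>0$. There is a smooth metric $\hat g$ on $\mathbb H^n$, equal to $g_0$ outside a compact subset of $B_3$, with the following properties.
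\begin{itemize}
\item[(a)] $|\sec(\hat g)+1|\leq\delta/2$.
\item[(b)] $\displaystyle\int_{B_3}\big(\Scal_{\hat g}+n(n-1)\big)\,dv_{\hat g}<0$.
\item[(c)] If a $\hat g$-geodesic segment has both endpoints outside $B_2$, then its $g_0$-length is at most its $\hat g$-length.
\end{itemize}
\end{proposition}

\noindent{\it Proof}. In horospherical coordinates,
\[
g_0=d\rho^2+e^{2\rho}(dx_1^2+\dots+dx_{n-1}^2).
\]
Fix a non-zero function $a\in C_c^\infty(B_1)$, and a function $b\in C_c^\infty(B_3)$ with $0\leq b\leq 1$ and $b=1$ on $B_2$. For $\kappa\in(0,1)$ and a large number $N$, set
\[
\varepsilon=\kappa N^{-2},\qquad \beta=N^{-9/4},\qquad u=\varepsilon\,a\sin(Ne^{\rho}),
\]
and define
\[
g_1=d\rho^2+e^{2\rho}\big(e^{2u}dx_1^2+e^{-2u}dx_2^2+dx_3^2+\dots+dx_{n-1}^2\big),
\qquad \hat g=e^{2\beta b}g_1 .
\]
Below, $C$ and the constants in $O(\cdot)$ depend only on $n$, $r$, $a$ and $b$.

\smallskip
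{\it Proof of (a)}. We have
\begin{equation}\label{close}
\|\hat g-g_0\|_{C^1}\leq C/N,\qquad \|\hat g-g_0\|_{C^2}\leq C(\kappa+\beta),
\end{equation}
and the same bounds hold for $g_1$. So (a) holds if $\kappa$ is small and $N$ is large. From now on $\kappa$ is fixed, and $N\to\infty$.

\smallskip
{\it Proof of (b)}. For a metric $d\rho^2+g_\rho$, whose level sets have shape operator $A$ and mean curvature $H=\tr A$, the Gauss and Riccati equations give
\[
\Scal=\Scal(g_\rho)-2\partial_\rho H-H^2-|A|^2 .
\]
For $g_1$, the eigenvalues of $A$ are $1+u_\rho,\ 1-u_\rho,\ 1,\dots,1$. Hence $H=n-1$ and
\[
\Scal_{g_1}+n(n-1)=\Scal(g_\rho)-2u_\rho^2 .
\]
The function $u$ and its first two derivatives in $x$ are $O(\varepsilon)$. Linearizing the scalar curvature at the flat metric, we get
\[
\Scal(g_\rho)=2e^{-2\rho}(u_{x_1x_1}-u_{x_2x_2})+O(\varepsilon^2).
\]
The volume form of $g_1$ is $dv_0=e^{(n-1)\rho}d\rho\,dx$, the same as that of $g_0$. So the linear term has integral zero. Moreover,
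\[
u_\rho^2=\varepsilon^2N^2a^2e^{2\rho}\cos^2(Ne^\rho)+O(\varepsilon^2N).
\]
By the Riemann--Lebesgue lemma,
\[
\int_{B_3}\big(\Scal_{g_1}+n(n-1)\big)\,dv_{g_1}
=-\kappa^2N^{-2}\Big(\int a^2e^{2\rho}dv_0+o(1)\Big).
\]
By (\ref{close}), the conformal factor $e^{2\beta b}$ changes this integral by $O(\beta)=o(N^{-2})$. This proves (b) for large $N$.

\smallskip
{\it Proof of (c)}. Let $q=e^{2\rho}(dx_1^2-dx_2^2)$, so that $g_0=g_1-2uq+O(u^2)$. Let $\gamma$ be a $\hat g$-geodesic of unit speed. Then $|\gamma'|_{g_1}^2=e^{-2\beta b}\leq 1-\beta b$. Using $\sqrt y\leq(1+y)/2$, we obtain
\begin{equation}\label{speed}
|\gamma'|_{g_0}\leq 1-\tfrac12\beta b-u\,q(\gamma',\gamma')+Cu^2 .
\end{equation}
Suppose that the endpoints of $\gamma$ lie outside $B_2$. Consider the maximal time intervals during which $\gamma$ stays in $B_2$, and keep those during which it meets $B_1$. Outside these intervals $u(\gamma)=0$, so $|\gamma'|_{g_0}\leq1$. It is therefore enough to prove that, on each such interval $J$,
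\begin{equation}\label{goal}
\int_J\big(|\gamma'|_{g_0}-1\big)\,ds\leq0 .
\end{equation}

The $g_0$-Hessian of $e^\rho$ is $e^\rho g_0$. By (\ref{close}), for large $N$ the function $\psi(s)=e^{\rho(\gamma(s))}$ satisfies $\psi''\geq1/C$ on $J$. Since $\psi$ is bounded on $J$, this gives $|J|\leq C$. Also $|J|\geq r/2$, because $\gamma$ joins $\partial B_2$ to $B_1$.

Put $F(s)=a(\gamma)\,q(\gamma',\gamma')$. As $\gamma$ is a $\hat g$-geodesic, (\ref{close}) gives $|F|+|F'|\leq C$ on $J$. Van der Corput's lemma for a phase with $\psi''\geq 1/C$ (see \cite[Chapter VIII, \S1.2]{St}) yields
\[
\Big|\int_JF\sin(N\psi)\,ds\Big|\leq CN^{-1/2}\Big(\sup_J|F|+\int_J|F'|\,ds\Big)\leq CN^{-1/2}.
\]
Since $b(\gamma)=1$ on $J$, integrating (\ref{speed}) gives
\[
\int_J\big(|\gamma'|_{g_0}-1\big)\,ds\leq-\frac r4N^{-9/4}+CN^{-5/2}+CN^{-4}.
\]
This is negative for large $N$, uniformly in $\gamma$ and $J$. Hence (\ref{goal}) holds, and (c) follows. \hfill$\square$

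\section{Proof of Theorem \ref{T4}}

We insert the deformation of Section 5 in one half of a long cyclic cover of a hyperbolic manifold. The entropy is then determined by the undeformed half, while the deformed half makes the volume grow faster.

\medskip

\noindent{\bf Step 1. The initial metrics}. By Millson \cite{Mi}, for every $n\geq3$ there is a closed hyperbolic $n$-manifold containing an embedded, connected, two-sided, non-separating, totally geodesic closed hypersurface. Cutting along it gives a compact connected hyperbolic manifold $X$ with two totally geodesic boundary components. Choose $r>0$ so that the closure of $B_3$ embeds isometrically in the interior of $X$. Let $\widehat X$ be obtained from $X$ by replacing the metric on this ball with the metric $\hat g$ of Proposition \ref{P4}.

For $k\geq3$, glue cyclically $k$ consecutive copies of $X$ and $k$ consecutive copies of $\widehat X$. This gives a closed Riemannian manifold $(M_k,g^k)$. It also carries the hyperbolic metric $g_0$ of a $2k$-fold cyclic cover. Let $Y_k\subset M_k$ be the union of the copies of $X$. On $Y_k$ we have $g^k=g_0$.

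By Proposition \ref{P4}(b), the mean scalar curvature of $g^k$ is
\begin{equation}\label{mean}
\overline{\Scal}(g^k)=-n(n-1)-n\theta,
\end{equation}
where $\theta>0$ does not depend on $k$.

Choose the base point $o\in\widetilde M_k=\mathbb H^n$ above $Y_k$, and take a minimizing $g^k$-geodesic from $o$ to $\gamma o$. Apply Proposition \ref{P4}(c) to each of its passages through a lift of a deformed ball. This gives $d_{g_0}(o,\gamma o)\leq d_{g^k}(o,\gamma o)$ for all $\gamma\in\pi_1(M_k)$. Hence
\begin{equation}\label{up}
h(g^k)\leq h(g_0)=n-1 .
\end{equation}

\noindent{\bf Step 2. The entropy of the undeformed half}. The boundary of $Y_k$ is totally geodesic. So the component $\widetilde Y_k$ of its preimage which contains $o$ is a convex subset of $\mathbb H^n$. Let $\Gamma_k\subset\pi_1(M_k)$ be its stabilizer, and set
\[
d_k=\limsup_{r'\to\infty}\frac1{r'}\log\#\{\gamma\in\Gamma_k:\ d_{g_0}(o,\gamma o)\leq r'\}.
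\]
We claim that
\begin{equation}\label{crit}
\lim_{k\to\infty}d_k=n-1 .
\end{equation}

The manifold $\mathbb H^n/\Gamma_k$ contains $Y_k=\widetilde Y_k/\Gamma_k$. Take a function which equals $1$ on the $k-2$ inner copies of $X$, and is cut off in a fixed way in the two outer copies. Its Rayleigh quotient is $O(1/k)$. So the bottom of the spectrum of $\mathbb H^n/\Gamma_k$ tends to $0$. By the Elstrodt--Patterson--Sullivan theorem \cite{Su}, this bottom equals $d_k(n-1-d_k)$ if $d_k\geq(n-1)/2$, and $(n-1)^2/4$ otherwise. This proves (\ref{crit}).

For $\gamma\in\Gamma_k$, the $g_0$-geodesic from $o$ to $\gamma o$ lies in $\widetilde Y_k$. Therefore, for any metric $g$ on $M_k$ and any $\ell>0$,
\begin{equation}\label{low}
g\leq\ell^2g_0\ \text{ on }Y_k\quad\Longrightarrow\quad h(g)\geq d_k/\ell .
\end{equation}

\noindent{\bf Step 3. The flow}. Let $g^k(t)$ be the Ricci flow starting from $g^k$. The curvature tensor of $g^k$ and its first two covariant derivatives are bounded independently of $k$. By the doubling time estimate, and the maximum principle applied to the evolution equations of these tensors \cite{Ha}, there is $T>0$ independent of $k$ such that the flows exist on $[0,T]$ and the three tensors remain uniformly bounded there. In what follows, $C$ is independent of $k$ and of $t\in[0,T]$.

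It follows that $|\partial_t^2g^k|\leq C$, and that the time derivatives of the sectional curvatures and of the mean scalar curvature are bounded by $C$. By Proposition \ref{P4}(a), after decreasing $T$ we have
\[
|\sec(g^k(t))+1|\leq\delta,\qquad\forall\,t\in[0,T].
\]

At time $0$, we have $\partial_tg^k=2(n-1)g_0$ on $Y_k$. Hence
\[
g^k(t)\leq\big(1+2(n-1)t+Ct^2\big)g_0\quad\text{on }Y_k .
\]
By (\ref{up}) and (\ref{low}), this gives
\begin{equation}\label{ent}
\log\frac{h(g^k(t))}{h(g^k(0))}\geq\log\frac{d_k}{n-1}-(n-1)t-Ct^2 .
\end{equation}
On the other hand, $\frac d{dt}\log\Vol=-\overline{\Scal}$, so (\ref{mean}) gives
\begin{equation}\label{vol}
\frac1n\log\frac{\Vol(g^k(t))}{\Vol(g^k(0))}\geq(n-1+\theta)t-Ct^2 .
\end{equation}
Adding (\ref{ent}) and (\ref{vol}), we obtain
\[
\log\frac{\mathcal E(g^k(t))}{\mathcal E(g^k(0))}\geq\log\frac{d_k}{n-1}+\theta t-2Ct^2 .
\]
Fix $t_*\in(0,T]$ with $\theta t_*>2Ct_*^2$. By (\ref{crit}), for $k$ large enough,
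\[
\mathcal E(g^k(t_*))>\mathcal E(g^k(0)).
\]

The metrics $g^k(t)$ are negatively curved. So $h(g^k(t))$ is the topological entropy of an Anosov geodesic flow \cite{M1}, and it is a $C^1$ function of $t$ by \cite{KKPW}. Consequently $\frac d{dt}\mathcal E(g^k(t))>0$ on some interval $[t_0,t_0+\tau]\subset[0,t_*]$. The flow $g(t)=g^k(t_0+t)$, $t\in[0,\tau]$, has all the properties stated in Theorem \ref{T4}. \hfill$\square$

\end{document}
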